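\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\counterwithin{equation}{subsection}
\counterwithout{subsection}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{intro-conjecture}[intro]{Conjecture}
\newtheorem{intro-theorem}[intro]{Theorem}
\newtheorem{intro-corollary}[intro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
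\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\me}{\widetilde{\alpha}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\DM}{DM}

\begin{document}

\title{Algebraic Cycles and Higher Du Bois Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B05, 14C15, 14E18, 14F42, 19D35}

\begin{abstract}
Conjectures of Burke and of Burke--Popa--Shen predict that higher rational singularities are invisible to cycles of small dimension or codimension. We prove results of this kind at every level $m$, for local complete intersections whose minimal exponent exceeds a fractional power of the dimension. For instance, if $m\geq 1$, an isolated hypersurface singularity in $n$ variables with minimal exponent at least $6n^{m/(m+1)}$ is $RCH_m$-trivial. We also obtain Poincar\'e duality for motivic cohomology in weights at most $m$, and vanishing of negative homotopy $K$-groups. This is a local form of the theorem of Esnault--Levine--Viehweg, with no homogeneity assumption and no bound on the degrees of the equations.
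\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The generalized Bloch conjecture predicts that vanishing Hodge numbers force small Chow groups. Let $Z\subset\PP^{n-1}$ be a smooth complex hypersurface of degree $e\geq 3$. Hodge theory suggests that
\[
CH_j(Z)_\Q\simeq\Q \quad\text{for all } 0\le j\leq m
\]
as soon as $n>(m+1)e$. For $m=0$ this is a theorem of Roitman \cite{roitman}. For $m>0$, Paranjape \cite{paranjape} obtained the conclusion for $n$ sufficiently large, and Esnault--Levine--Viehweg \cite{elv} obtained it for
\[
n>\binom{e+m}{m+1}.
\]
The linear bound remains open.

These are statements about the singularity at the vertex of the cone over $Z$, and one can ask for analogues at an arbitrary singular point. For zero-cycles there is a good answer. Hacon and McKernan \cite{hm} proved that the fibers of a resolution of a klt variety are rationally chain connected, and Burke \cite{burke-dual} refined this to a statement about complexes of zero-cycles.

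For higher-dimensional cycles there is a precise conjectural picture. A variety $X$ of dimension $d$ satisfies \emph{condition $D_m$} if, for every $p\leq m$, the duality morphism from the Du Bois complex $\underline{\Omega}^p_X$ to the dual of $\underline{\Omega}^{d-p}_X$ is an isomorphism. This holds for $m$-rational singularities. Its Chow-theoretic counterpart is the notion of \emph{$RCH_m$-trivial singularities} of \cite{burke}, recalled in \S\ref{sub complexes}. The cone over $Z$ is $RCH_m$-trivial exactly when $CH_j(Z)_\Q\simeq\Q$ for $0\le j\leq m$. We write $H^i(X,\Q(j))$ for cdh-motivic cohomology and $KH_i(X)$ for homotopy $K$-theory.

\begin{intro-conjecture}[{\cite{burke}, \cite[Conjectures C and G]{bps}}]\label{intro-conj}
Let $X$ be a normal complex variety of dimension $d\geq 2m+2$ satisfying condition $D_m$. Then:
\begin{enumerate}
\item $X$ has $RCH_m$-trivial singularities;
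\item if $X$ is projective, $H^i(X,\Q(j))=0$ whenever $i>2j$ and either $j\leq m$ or $i-j\geq d-m$;
\item $KH_{-i}(X)_\Q=0$ for $i\geq d-2m-1$.
\end{enumerate}
\end{intro-conjecture}

For projective varieties, \cite{bps} settles weights zero and one and the two lowest $KH$-groups. It treats the third lowest group for isolated klt singularities, as well as special classes such as quotient and toric singularities. We know of no earlier theorem that deduces (1) for some $m>0$ from a Hodge-theoretic hypothesis on a general class of singularities.

In this paper we prove such a theorem for every $m$. Let $X$ be a singular hypersurface in a smooth variety of dimension $n$, with minimal exponent $\me(X)$. We regard
\[
e(X):=n/\me(X)
\]
as the degree of its singularities. For the cone over $Z$ it equals $e$. Since $X$ is $m$-rational if and only if $\me(X)>m+1$, Conjecture \ref{intro-conj} predicts $RCH_m$-triviality when $n>(m+1)\,e(X)$.

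\begin{intro-theorem}\label{intro-thm hypersurface}
Let $X$ be a singular hypersurface with isolated singularities in a smooth complex variety of dimension $n$. If
\[
n\geq 3\big(3\,e(X)\big)^{m+1},
\]
then $X$ has $RCH_m$-trivial singularities. For $m\geq 1$, this applies whenever $\me(X)\geq 6\,n^{m/(m+1)}$.
\end{intro-theorem}

Thus a bound of the same order $e^{m+1}$ as in \cite{elv} holds for all isolated hypersurface singularities. The theorem falls short of Conjecture \ref{intro-conj}, whose hypothesis on $\me(X)$ does not depend on $n$. Any lowering of the exponent $m+1$ would, however, lower the order of the bound of \cite{elv} for smooth projective hypersurfaces.

The same proof gives a criterion in terms of the Milnor number. For comparison, the cone over $Z$ has Milnor number $(e-1)^n$.

\begin{intro-corollary}\label{intro-cor milnor}
Let $e\geq1$ be a real number with $n\geq 3(3e)^{m+1}$. Then every isolated hypersurface singularity in $n$ variables with Milnor number at most $e^n$ is $RCH_m$-trivial.
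\end{intro-corollary}

Our main result allows non-isolated singularities and arbitrary codimension. Let $M(X)$ be the Voevodsky motive of $X$ with rational coefficients, and let $\LL=\Q(1)[2]$. Recall that a local complete intersection is \emph{$k$-Du Bois} if $\Omega_X^p\to\underline{\Omega}^p_X$ is a quasi-isomorphism for $p\leq k$.

\begin{intro-theorem}\label{intro-thm main}
Let $X$ be a singular $k$-Du Bois local complete intersection of pure codimension $r$ in a smooth complex variety $V$ of dimension $n$. Suppose that
\[
\codim_V X_\sing\ \geq\ 3r\Big(\frac{3rn}{k+1}\Big)^{m+1}.
\]
Then the cone of $M(X_\reg)\to M(X)$ is the tensor product of $\LL^{m+1}$ with an effective motive. The inequality holds automatically if $k+1\geq 3r^2\,n^{(m+1)/(m+2)}$.
\end{intro-theorem}

In other words, modulo $\LL^{m+1}$ the singular locus can be removed, just as if $X$ were smooth. We deduce the following.

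\begin{intro-theorem}\label{intro-thm cycles}
Under the hypotheses of Theorem \ref{intro-thm main}, set $d=\dim X$.
\begin{enumerate}
\item For all $i$ and all $j\leq m$, there is an isomorphism $H^i(X,\Q(j))\simeq CH^j(X,2j-i)_\Q$.
\item $H^i(X,\Q(j))=0$ whenever $i>2j$ and either $j\leq m$ or $i-j>d-m$.
\item $KH_{-i}(X)_\Q=0$ for $i\geq d-2m$.
\item If $X$ has isolated singularities, then they are $RCH_m$-trivial.
\item If $X$ is projective and $X_\bullet\to X$ is a hyperresolution, then for $j\leq m$ the complex
\[
\cdots\to CH_j(X_2)_\Q\to CH_j(X_1)_\Q\to CH_j(X_0)_\Q
\]
is exact in positive degrees.
\end{enumerate}
\end{intro-theorem}

Part (1) is a form of $\Q$-factoriality in higher codimension: it allows cycles of codimension at most $m$ on $X$ to be pulled back along any morphism from a smooth variety. The second range in (2) and the range in (3) are shorter by one than those in Conjecture \ref{intro-conj}.

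The proof uses neither the minimal model program nor a description of a resolution of $X$. The arguments of \cite{roitman,paranjape,elv} rest on linear subspaces, which a general singularity does not contain. We replace them with germs of maps $(\A^{m+1},0)\to V$, which we call discs, and proceed in three steps.

First, Proposition \ref{prop family} uses Musta\c{t}\u{a}'s theorem on jet schemes to produce a large projective family of discs having small contact with the Jacobian ideal. Next, Proposition \ref{prop deform} shows that a translate of such a disc can be bent into $X$ wherever a section of an explicit vector bundle vanishes. It combines Tougeron's implicit function theorem \cite{tougeron} with division by the square of the Jacobian ideal, as in Drinfeld's finite-dimensional model for arc spaces \cite{drinfeld}. Finally, the Euler number of this bundle is nonzero. This exhibits the local motive of $X$ as a summand of a motive divisible by $\LL^{m+1}$, with no need for transversality.

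\section{Preliminaries}

\subsection{Motives with supports}\label{sub motives}

In this section, we fix notation for motives and prove two formal lemmas. Varieties are quasi-projective, and $K$ is a field of characteristic zero.

We use the categories $\DM(S)$ of constructible motives with rational coefficients, together with their six operations, duality and continuity \cite{cd}. For a separated scheme of finite type $a\colon W\to\Spec K$ and a closed subset $T\subset W$, set
\[
\omega_W=a^!\Q,\qquad M(W)=a_!\omega_W,\qquad M_T(W)=(a|_T)_!(\omega_W|_T).
\]
Thus $M_T(W)$ is the cone of $M(W\setminus T)\to M(W)$. A morphism $g\colon W'\to W$ induces a map $M_{T'}(W')\to M_T(W)$ whenever $g^{-1}(T)\subset T'$. An \emph{\'etale neighborhood} of $T$ is an \'etale morphism $W'\to W$ which is an isomorphism over $T$. It induces an isomorphism $M_T(W')\simeq M_T(W)$.

We will need the following standard facts; see \cite{cd,cd-integral} and the review in \cite{bps}.
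\begin{itemize}
\item The group $H^i(W,\Q(j))=\Hom(M(W),\Q(j)[i])$ is cdh-motivic cohomology. It vanishes if $j<0$ or if $i-j>\dim W$.
\item If $W$ has pure dimension $d$, then $\Hom(\Q_W,\omega_W(j-d)[i-2d])\simeq CH^j(W,2j-i)_\Q$. This group vanishes for $i>2j$.
\item There is a decomposition $KH_{-i}(W)_\Q\simeq\bigoplus_j H^{2j+i}(W,\Q(j))$.
\end{itemize}

\begin{definition}
Let $\cC(S)\subset\DM(S)$ be the smallest full subcategory that contains $M_S(Y)=p_!p^!\Q$ for every smooth $p\colon Y\to S$ and is closed under extensions, direct summands and the shift $[1]$. An object is \emph{divisible by $\LL^c$} if it lies in $\cC(S)\otimes\LL^c$.
\end{definition}

The objects of $\cC(K)$ are effective, and $\cC(K)$ is closed under cones. By resolution of singularities and the blow-up triangle, it contains every $M(W)$, and hence every $M_T(W)$.

\begin{lemma}\label{lem quasi-finite}
Let $N\to Z$ be a smooth morphism of relative dimension $c$, and let $\Sigma\subset N$ be a closed subset which is quasi-finite over $Z$. Then $M_\Sigma(N)$ is divisible by $\LL^c$.
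\end{lemma}

\begin{proof}
Give $\Sigma$ its reduced structure, and let $q\colon\Sigma\to Z$ be the projection. By smoothness, $\omega_N|_\Sigma\simeq q^*\omega_Z\otimes\LL^c$. In characteristic zero, $q$ is unramified at the generic points of $\Sigma$. An unramified morphism is, locally on its source, a closed embedding followed by an \'etale morphism. By Noetherian induction, $\Sigma$ therefore has a finite stratification whose strata $\Sigma_i$ are closed subschemes of \'etale $Z$-schemes $Z_i$. The localization triangles express $M_\Sigma(N)$ as an iterated extension of the objects $M_{\Sigma_i}(Z_i)\otimes\LL^c$.
\end{proof}

\begin{lemma}\label{lem euler}
Let $\cE$ be a vector bundle of rank $\rho$ on $W$, and let $Z$ be the zero scheme of any section. For every closed $T\subset W$, cap product with $c_\rho(\cE)$ factors as
\[
M_T(W)\to M_{T\cap Z}(Z)\otimes\LL^\rho\to M_T(W)\otimes\LL^\rho,
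\]
where the second map is induced by the inclusion $i\colon Z\to W$.
\end{lemma}

\begin{proof}
Pulling back the Thom class along the section lifts $c_\rho(\cE)$ to cohomology with supports in $Z$. This is a factorization $\Q_W\to i_*\Q_Z\to\Q_W\otimes\LL^\rho$. Its dual is $\omega_W\otimes\LL^{-\rho}\to i_*\omega_Z\to\omega_W$. Now restrict to $T$ and apply $(a|_T)_!$.
\end{proof}

\subsection{Minimal exponents and the Jacobian ideal}

In this section, we convert the Du Bois hypothesis into a lower bound for a log canonical threshold.

Let $V$ be smooth of dimension $n$. For a nonzero ideal $\fb\subset\OO_V$, let $J_\nu(\fb)$ be the scheme of $\nu$-jets of the subscheme it defines. Musta\c{t}\u{a} \cite{mustata-jets} proved that
\begin{equation}\label{eqn jets}
\dim J_\nu(\fb)\leq(\nu+1)\big(n-\lct(\fb)\big),
\end{equation}
with equality when $\nu+1$ is sufficiently divisible.

Suppose that $X\subset V$ is locally defined by a regular sequence $f=(f_1,\ldots,f_r)$. In \'etale coordinates, let $\fj$ be the ideal of $r\times r$ minors of the Jacobian matrix $Df$, and set
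\[
\fa_X=(f_1,\ldots,f_r)+\fj.
\]
This ideal does not depend on the choices, and its zero set is $X_\sing$.

For the rest of this section the ground field is $\C$. The minimal exponent $\me(h)$ of a function $h$ is the negative of the largest root of $b_h(s)/(s+1)$, where $b_h$ is the Bernstein--Sato polynomial. Its local version does not increase under restriction to a smooth subvariety on which $h$ is not identically zero \cite[Theorem E]{mp-exponent}. The minimal exponent of $X$ is computed locally by
\begin{equation}\label{eqn cayley}
\me(X)=\me(g),\qquad g=y_1f_1+\cdots+y_rf_r\ \text{ on }\ V\times(\A^r\setminus\{0\}),
\end{equation}
and $X$ is $k$-Du Bois if and only if $\me(X)\geq k+r$; see \cite{cdmo,mp-lci}.

\begin{proposition}\label{prop lct}
If $X$ is singular, then $\lct(\fa_X)\geq(\me(X)-r+1)/r$. In particular, if $X$ is $k$-Du Bois, then $\lct(\fa_X)\geq (k+1)/r$.
\end{proposition}

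We begin with the case of one equation. An inequality in the opposite direction appears in \cite{ckm}, and a closely related threshold is studied in \cite{mustata-invariants}.

\begin{lemma}\label{lem lct}
Let $h$ be a nonzero function on $V$ with singular zero scheme, and let $\fb=(h,\partial_1h,\ldots,\partial_nh)$. Then $\me(h)\leq\lct(\fb)$.
\end{lemma}

\begin{proof}
Set $\ell=\lct(\fb)$ and consider
\[
H=y_0h+y_1\partial_1h+\cdots+y_n\partial_nh\quad\text{on } V\times\A^{n+1}.
\]
By \cite{mustata-bs}, $b_H(s)/(s+1)$ is the Bernstein--Sato polynomial of $\fb$, and by \cite{bms} the latter vanishes at $-\ell$. Let $\mathcal N$ be the generalized $(-\ell)$-eigenspace of $s$ on
\[
(s+1)\cdot\big(\mathscr D[s]H^s/\mathscr D[s]H^{s+1}\big).
\]
Its support $\Gamma$ is the set of points where $-\ell$ is a root of the local reduced Bernstein--Sato polynomial of $H$. So $\Gamma$ is nonempty and closed, it lies in the singular locus of $\{H=0\}$, and it is stable under scaling of $y$. In particular, it contains a point $(x,0)$.

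We claim that every component $\Gamma'$ of $\Gamma$ is stable under translation in $y_0$. Let $\zeta$ be a conormal covector to $\Gamma'$ at a general point $(x',y')$. By Kashiwara's equivalence, $\zeta$ lies in the characteristic variety of $\mathcal N$, hence in that of $\mathscr D[s]H^s$. By \cite[Theorem 5.3]{kashiwara}, it is a limit of covectors $\lambda_a\,dH(x_a,y_a)$ with $\lambda_a\in\C$. Their components along $dy_1,\ldots,dy_n$ are the numbers $\lambda_a\partial_ih(x_a)$, which are therefore bounded. Since $h(x')=0$, the \L{}ojasiewicz gradient inequality gives $|h|^\theta\leq C\|dh\|$ near $x'$ for some $\theta<1$. Hence the component $\lambda_ah(x_a)$ along $dy_0$ tends to zero. Thus $\partial/\partial y_0$ is tangent to $\Gamma'$ at a general point, which proves the claim.

It follows that $(x;1,0,\ldots,0)\in\Gamma$, so the minimal exponent of $H$ at this point is at most $\ell$. The restriction of $H$ to $V\times\{(1,0,\ldots,0)\}$ is $h$, and the lemma follows.
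\end{proof}

\begin{proof}[Proof of Proposition \ref{prop lct}]
We may work locally on $V$. Let $\fb$ be generated by the function $g$ of \eqref{eqn cayley} and its partial derivatives. Equivalently, $\fb$ is generated by the $f_i$ and the entries of $y\cdot Df$. Lemma \ref{lem lct} gives $\lct(\fb)\geq\me(X)$.

Let $\gamma$ be an arc on $V$ along which $\fa_X$ has order at least $ra$. One of the $r$ elementary divisors of $Df(\gamma)$ then has order at least $a$. So there is $y\in\C[[t]]^r$ with $y(0)\neq0$ and $y\cdot Df(\gamma)\equiv0\bmod t^a$. As $\epsilon$ runs over the units of $\C[t]/t^a$, the pairs $(\gamma,\epsilon y)$ give an $a$-dimensional family in $J_{a-1}(\fb)$.

By \eqref{eqn jets}, the $(a-1)$-jets of such arcs $\gamma$ form a set of dimension at most $a(n+r-\lct(\fb))-a$. Its codimension in the $(a-1)$-jets of $V$ is at least $a(\me(X)-r+1)$. The same bound then holds for the codimension of $J_{ra-1}(\fa_X)$. For sufficiently divisible $a$, this codimension equals $ra\cdot\lct(\fa_X)$.
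\end{proof}

\section{Divisibility of local motives}

\subsection{Projective families of discs}

Our goal in this and the next two sections is the following local theorem.

\begin{theorem}\label{thm local}
Let $X$ be a local complete intersection of pure codimension $r$ in a smooth $K$-variety $V$ of dimension $n$. Let $c\geq1$, set $\ell=\lct(\fa_X)$, and suppose that
\begin{equation}\label{eqn hypothesis}
\codim_V X_\sing\geq 3r\,(3n/\ell)^c.
\end{equation}
Then $M_x(X)$ is divisible by $\LL^c$ for every singular point $x\in X(K)$.
\end{theorem}

After shrinking, we may assume that $V$ is affine, that $X$ is defined by $f=(f_1,\ldots,f_r)$, and that $z_1,\ldots,z_n$ are \'etale coordinates whose only common zero is $x$. We view the $f_i$ and the elements of $\fa=\fa_X$ in the henselization $K\langle z\rangle$ of $K[z]$ at the origin. If $(B,I)$ is a henselian pair over $K$ and $v$ is an $n$-tuple in $I$, then $z\mapsto v$ extends uniquely to a map of pairs $K\langle z\rangle\to B$. We write $f(v)$ for the image of $f$, and $\fa(v)$ and $\fj(v)$ for the ideals generated by the images of $\fa$ and $\fj$.

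Define
\[
\nu=\lceil 2n/\ell\rceil-1,\qquad \rho=r\bigg(\binom{2\nu+c}{c}-1\bigg).
\]
Since $\ell\leq n$, we have $2\leq\nu+1\leq 3n/\ell$. Moreover, $c<\binom{\nu+c}{c}\leq(\nu+1)^c$ and $\binom{2\nu+c}{c}\leq2(\nu+1)^c$. Therefore \eqref{eqn hypothesis} implies
\begin{equation}\label{eqn numerics}
\rho+c<\rho+\binom{\nu+c}{c}\leq\codim_V X_\sing\leq n\leq(\nu+1)\ell-n.
\end{equation}

Let $t=(t_1,\ldots,t_c)$ and $\fn=(t_1,\ldots,t_c)$. Denote by $\cU$ the affine space of $n$-tuples $u(t)$ of polynomials of degree at most $\nu$ with $u(0)=0$. We think of $u$ as a disc in $V$ centered at $x$. A geometric point $u$ of $\cU$ is \emph{good} if:
\begin{enumerate}
\item[(G1)] $\fn^\nu\subset\fa(u)$ in the ring of power series in $t$; and
\item[(G2)] the linear part of $u$ sends no nonzero vector into the tangent cone of $X_\sing$ at $x$.
\end{enumerate}

\begin{lemma}\label{lem bad}
The discs which are not good lie in a closed subset of $\cU$ of codimension at least $\rho+1$ which is stable under the rescalings $u(t)\mapsto u(st)$.
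\end{lemma}

\begin{proof}
Both conditions are invariant under Galois conjugation and under rescaling by $s\neq0$. It is therefore enough to bound the dimension of the locus where they fail, and we may assume that $K$ is algebraically closed. The failure of (G2) has codimension at least $\codim_VX_\sing-(c-1)$, which exceeds $\rho$ by \eqref{eqn numerics}.

Set $A=K[t]/\fn^{\nu+1}$. If (G1) fails, then by Nakayama's lemma some linear form $\lambda$ on $A$ vanishes on $\fa(u)A$ but not on $\fn^\nu A$. Fix a form $\lambda$ which is nonzero on $\fn^\nu A$, and consider the closed set
\[
\cU_\lambda=\{u\in\cU:\lambda(\fa(u)A)=0\}.
\]
We claim that
\begin{equation}\label{eqn codim}
\codim\cU_\lambda\geq(\nu+1)\ell-n.
\end{equation}
Up to scalars, $\lambda$ moves in a family of dimension $\binom{\nu+c}{c}-1$. So the claim and \eqref{eqn numerics} prove the lemma.

We first reduce to the case where $\lambda$ is homogeneous. Let $\lambda^{(a)}$ be its component of degree $a$, and put $\lambda_s=\sum_as^{\nu-a}\lambda^{(a)}$. For $s\neq0$, we have $u\in\cU_\lambda$ if and only if $u(st)\in\cU_{\lambda_s}$. Let $\Gamma$ be a component of $\cU_\lambda$. The closure in $\A^1\times\cU$ of
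\[
\{(s,u(st)):s\neq0,\ u\in\Gamma\}
\]
is irreducible of dimension $\dim\Gamma+1$, and it contains $(0,0)$. Its fiber over $s=0$ has dimension $\dim\Gamma$ and lies in $\cU_{\lambda_0}$. We may thus replace $\lambda$ by $\lambda_0=\lambda^{(\nu)}$.

Since $\nu$th powers of linear forms span the forms of degree $\nu$, we may assume that $\lambda(t_1^\nu)\neq0$. Let $\cU_1\subset\cU$ be the linear subspace of discs depending only on $t_1$. It has dimension $n\nu$. If $u\in\cU_1\cap\cU_\lambda$, then $t_1^\nu\notin\fa(u)A$, so $u$ defines a point of $J_\nu(\fa)$. By \eqref{eqn jets},
\[
\codim_{\cU_1}(\cU_1\cap\cU_\lambda)\geq n\nu-(\nu+1)(n-\ell)=(\nu+1)\ell-n.
\]
Every component of $\cU_\lambda$ is stable under rescaling, so it meets $\cU_1$ at the origin. Intersecting with $\cU_1$ cannot increase its codimension, and \eqref{eqn codim} follows.
\end{proof}

Let
\[
\DD=\Spec_{\PP^\rho}\ \bigoplus_{\alpha\in\mathbb N^c}\OO(|\alpha|)\,t^\alpha.
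\]
This is a vector bundle of rank $c$ on $\PP^\rho$. Its fibers carry coordinates $t$, well defined up to a common scalar.

\begin{proposition}\label{prop family}
There is a morphism $u\colon\DD\to\A^n$ whose restriction to every geometric fiber is a good disc.
\end{proposition}

\begin{proof}
Take variables $w_{i,\alpha}$ for $1\leq i\leq n$ and $1\leq|\alpha|\leq\nu$, and define a finite surjection $w\mapsto u_w$ onto $\cU$ by
\[
u_w(t)=\Big(\sum_\alpha w_{i,\alpha}^{|\alpha|}\,t^\alpha\Big)_{1\leq i\leq n}.
\]
Then $u_{sw}(t)=u_w(st)$. The preimage of the closed set in Lemma \ref{lem bad} is thus a cone of codimension at least $\rho+1$. A general linear subspace of dimension $\rho+1$ meets this cone only at the origin. On its projectivization $\PP^\rho$, each $w_{i,\alpha}^{|\alpha|}$ is a section of $\OO(|\alpha|)$, so the formula above defines the required morphism.
\end{proof}

\subsection{Bending discs into the singularity}

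We now translate these discs so that they are centered at nearby points of $X$, and we determine when they can be corrected to lie inside $X$. The correction comes from the following form of Tougeron's theorem \cite{tougeron}, whose proof we recall.

\begin{lemma}\label{lem tougeron}
Let $(B,I)$ be a henselian pair over $K$, let $\fn\subset I$ be an ideal, and let $v$ be an $n$-tuple in $I$. If the entries of $f(v)$ lie in $\fn\,\fa(v)^2$, then there is an $n$-tuple $\xi$ in $\fn\,\fj(v)$ with $f(v+\xi)=0$.
\end{lemma}

\begin{proof}
Since $\fa=(f)+\fj$, we can write $f(v)=Qf(v)+h$, where the matrix $Q$ has entries in $\fn$ and $h$ has entries in $\fn\,\fj(v)^2$. The matrix $1-Q$ is invertible. Hence, if $\delta_a$ are the maximal minors of $Df(v)$,
\[
f(v)=\sum_{a,b}\delta_a\delta_b\,h_{ab},\qquad h_{ab}\in\fn B^r.
\]
Cramer's rule gives $n\times r$ matrices $N_b$ with $Df(v)N_b=\delta_b\cdot\mathrm{Id}$. We look for $\xi=\sum_a\delta_a\eta_a$ with $\eta_a\in\fn B^n$. Taylor's formula reads
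\[
f(v+\xi)=\sum_a\delta_a\,Df(v)\eta_a+\sum_{a,b}\delta_a\delta_b\big(h_{ab}+q_{ab}(\eta)\big),
\]
where the $q_{ab}$ have order at least two in $\eta$ and are defined over the henselization of $B[\eta]$ along $(I,\eta)$. It therefore suffices to solve
\[
\eta_a+\sum_bN_b\big(h_{ab}+q_{ab}(\eta)\big)=0\qquad\text{for all }a.
\]
Modulo $\fn$ this system has the solution $\eta=0$, at which its Jacobian matrix is the identity. The pair $(B,\fn)$ is henselian, so the solution lifts.
\end{proof}

By Jouanolou's construction \cite{jouanolou}, there is an affine space bundle $G=\Spec R\to\PP^\rho$ with affine total space. We pull $\DD$ and $u$ back to $G$, along with the rank $\rho$ vector bundle
\[
\cE=\Big(\bigoplus_{1\leq|\alpha|\leq2\nu}\OO(|\alpha|)\,t^\alpha\Big)^{\oplus r}.
\]
A section of $\cE$ is an $r$-tuple of polynomial functions on $\DD$ of degree at most $2\nu$ without constant term.

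\begin{proposition}\label{prop deform}
Let $T=G\times\{x\}$. There exist
\begin{itemize}
\item an \'etale neighborhood $W$ of $T$ in $G\times X$, and a section of $\cE$ on $W$ with zero scheme $Z$;
\item an \'etale neighborhood $N$ of $T_Z=T\cap Z$ in $\DD\times_GZ$, where $T_Z$ is embedded by the zero section; and
\item a morphism $\varphi\colon N\to X$,
\end{itemize}
with the following properties:
\begin{enumerate}
\item on the preimage $Z'\subset N$ of the zero section, $\varphi$ is the projection $Z'\to X$;
\item $\varphi^{-1}(x)$ is quasi-finite over $Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_0$ be the henselization of $\OO(G\times X)$ along $T$. Let $p$ be the tuple of images of the $z_i$ in $B_0$, and let $\fp$ be the ideal it generates. Then $B_0/\fp=R$ and $f(p)=0$. Write $\fn$ for the ideal of the zero section of $\DD$, and let $B$ be the henselization of $B_0\otimes_R\OO(\DD)$ along $I=(\fp,\fn)$. Set
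\[
v=p+u,\qquad \fb=\fn\,\fa(v)^2\subset B.
\]

We first claim that $B/\fb$ is generated as a $B_0$-module by polynomials of degree at most $2\nu$.

Consider the situation modulo $\fp$, where $v=u$. Evaluate the initial forms of the elements of $\fa$ on the linear part of $u$. By (G2), the resulting homogeneous polynomials have no common zero outside the zero section of $\DD$. They therefore generate all forms of some degree $D$, so that $\fn^D\subset\fa(u)+\fn^{D+1}$. Nakayama's lemma gives
\begin{equation}\label{eqn nilpotent}
\fn^D\subset\fa(u)\quad\text{in }B/\fp B.
\end{equation}
Hence $B/(\fb+\fp B)$ is a finite $R$-module. By (G1), $\fn^{2\nu+1}$ vanishes in its fiber at each closed point of $G$. So this module is generated by polynomials of degree at most $2\nu$.

By Nakayama's lemma again, the claim will follow once we know that $B/\fb$ is finite over $B_0$. This ring is the henselization along $I$ of a finitely generated $B_0$-algebra $C$ with $C/IC=R$. By \eqref{eqn nilpotent}, we may choose $C$ so that $\fn$ is nilpotent in $C/\fp C$, which is then finite over $R$. Since $(B_0,\fp)$ is henselian, Zariski's main theorem and lifting of idempotents give $C=C_1\times C_2$, with $C_1$ finite over $B_0$ and $C_2=\fp C_2$. The henselization of $C$ is $C_1$, and the claim is proved.

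We can consequently write
\[
f(v)\equiv P\pmod{\fb},
\]
where $P$ is an $r$-tuple of polynomials of degree at most $2\nu$ with coefficients in $B_0$. Its constant term is $f(p)=0$. Thus $P$ is a section of $\cE$, defined on some affine \'etale neighborhood $W$ of $T$. Let $Z$ be its zero scheme.

The quotient $B_Z$ of $B$ by the coefficients of $P$ is the henselization of $\DD\times_GZ$ along $T_Z$. In $B_Z$, the entries of $f(v)$ lie in $\fn\,\fa(v)^2$. Lemma \ref{lem tougeron} provides $\xi$ with entries in $\fn\,\fj(v)$ such that $f(v+\xi)=0$. The tuple $v+\xi$ defines a morphism $\Spec B_Z\to X$, and it is congruent to $p$ modulo $\fn$. It therefore descends to a morphism $\varphi\colon N\to X$ satisfying (1).

It remains to arrange (2). Since $x$ is singular, $\fj\subset\fa\subset(z)$. Modulo $\fp$, the entries of $\xi$ thus lie in $\fn\cdot(u)$. By Nakayama's lemma and \eqref{eqn nilpotent},
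\[
(v+\xi)=(u)\supset\fa(u)\supset\fn^D\quad\text{in }B_Z/\fp B_Z.
\]
So $\varphi^{-1}(x)\to Z$ is quasi-finite at every point of $T_Z$. The locus where it fails to be quasi-finite is closed, and we remove this locus from $N$.
\end{proof}

\subsection{The Euler class argument}

\begin{proof}[Proof of Theorem \ref{thm local}]
Keep the notation of Proposition \ref{prop deform}, and let
\[
\pi\colon M_{T_Z}(Z)\to M_x(X)
\]
be induced by the projection. We show that $\pi$ has a section and that it factors through a motive divisible by $\LL^c$.

By excision and homotopy invariance, $M_T(W)\simeq M(\PP^\rho)\otimes M_x(X)$. The fundamental class $\LL^\rho\to M(\PP^\rho)$ and Lemma \ref{lem euler} give maps
\[
M_x(X)\otimes\LL^\rho\to M_T(W)\to M_{T_Z}(Z)\otimes\LL^\rho\xrightarrow{\ \pi\ }M_x(X)\otimes\LL^\rho.
\]
Since $\cE$ is pulled back from $\PP^\rho$, the composition is multiplication by
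\[
\int_{\PP^\rho}c_\rho(\cE)=\prod_{1\leq|\alpha|\leq2\nu}|\alpha|^r\neq0.
\]
Hence $\pi$ has a section.

Now set $\Sigma=\varphi^{-1}(x)$. By Proposition \ref{prop deform}(1), $\Sigma\cap Z'=T_Z$, and $\pi$ is the composition
\[
M_{T_Z}(Z)\simeq M_{T_Z}(Z')\to M_\Sigma(N)\xrightarrow{\ \varphi\ }M_x(X).
\]
Thus $M_x(X)$ is a direct summand of $M_\Sigma(N)$. The latter is divisible by $\LL^c$, by Proposition \ref{prop deform}(2) and Lemma \ref{lem quasi-finite}.
\end{proof}

\section{Applications to algebraic cycles}

\subsection{Removing the singular locus}

From now on, $X$ is a singular local complete intersection of pure codimension $r$ in a smooth complex variety $V$ of dimension $n$. We set $d=n-r$ and $c=m+1$.

By Proposition \ref{prop lct}, the inequality in Theorem \ref{intro-thm main} implies \eqref{eqn hypothesis}. All of the proofs below use only \eqref{eqn hypothesis}. Note that it gives $\codim_VX_\sing\geq3^{c+1}r$, and hence
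\begin{equation}\label{eqn sing small}
\codim_XX_\sing>2c.
\end{equation}

\begin{theorem}[{$\Rightarrow$ Theorem \ref{intro-thm main}}]\label{thm global}
Assume \eqref{eqn hypothesis}. Then $X_\sing$ has a finite stratification by smooth connected varieties $S$ such that $\omega_X|_S$ is divisible by $\LL^{c+\dim S}$. In particular, $M_{X_\sing}(X)$ is divisible by $\LL^c$.
\end{theorem}

\begin{proof}
Let $x$ be a scheme-theoretic point of $X_\sing$, with residue field $K$ of transcendence degree $\delta$. By continuity and Noetherian induction, it suffices for the first statement to show that the restriction of $\omega_X$ to $\Spec K$ is divisible by $\LL^{c+\delta}$.

Shrink $V$ and order its \'etale coordinates so that $z_1,\ldots,z_\delta$ give a transcendence basis of $K$. Let $X'\subset V'$ be the base change of $X\subset V$ along $\Spec K\to\A^\delta$. Then $V'$ is smooth over $K$ of dimension $n-\delta$, and $x$ defines a rational point $x'\in X'$. The map $\Spec K\to\A^\delta$ is a limit of \'etale maps, so $\omega_X$ pulls back to $\omega_{X'}\otimes\LL^\delta$. Therefore
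\[
\omega_X|_{\Spec K}\simeq M_{x'}(X')\otimes\LL^\delta.
\]

To apply Theorem \ref{thm local} to $X'$, we compare $\fa_{X'}$ with $\fa_X\OO_{V'}$. Let $\gamma$ be an arc on $V'$ with coefficients in a field $F\supset K$. For $i\leq\delta$, extend $\partial/\partial z_i$ from $\C(z_1,\ldots,z_\delta)$ to a derivation $\theta$ of $F$, acting coefficientwise on $F[[t]]$. The chain rule gives
\[
(\partial_if)(\gamma)=\theta\big(f(\gamma)\big)-\sum_{a>\delta}\theta\big(z_a(\gamma)\big)\,(\partial_af)(\gamma).
\]
Since $\theta$ does not lower the order in $t$, the first $\delta$ columns of $Df(\gamma)$ are combinations of the others modulo the ideal $(f(\gamma))$. The two ideals thus have the same order along every arc, and hence the same zero set and log canonical threshold. Restricting a log resolution of $\fa_X$ to $V'$ shows that $\lct(\fa_{X'})\geq\lct(\fa_X)$.

In passing from $X$ to $X'$, the ambient dimension has not increased, while the threshold and the codimension of the singular locus have not decreased. So $X'$ satisfies \eqref{eqn hypothesis}, and $M_{x'}(X')$ is divisible by $\LL^c$.

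Finally, let $a\colon S\to\Spec\C$ be a stratum. For $Y$ smooth over $S$, we have $a_!(M_S(Y)\otimes\LL^{\dim S})\simeq M(Y)$. Hence $a_!(\omega_X|_S)$ is divisible by $\LL^c$, and $M_{X_\sing}(X)$ is an iterated extension of these objects.
\end{proof}

For the last sentence of Theorem \ref{intro-thm main}, suppose that $k+1\geq3r^2n^{c/(c+1)}$. Proposition \ref{prop lct} shows that $\ell=\lct(\fa_X)$ satisfies $\ell^{c+1}\geq3r(3n)^c$, and in fact so does its lower bound $(k+1)/r$. Since $\codim_VX_\sing\geq\ell\geq(k+1)/r$, the required inequality follows.

\subsection{Motivic cohomology and negative $K$-groups}

\begin{proof}[Proof of Theorem \ref{intro-thm cycles}(1)--(3)]
(1) Motivic cohomology vanishes in negative weights. So for $j\leq m$, a motive divisible by $\LL^c$ has no nonzero map to any $\Q(j)[i]$. By Theorem \ref{thm global},
\[
H^i(X,\Q(j))\simeq H^i(X_\reg,\Q(j))\simeq CH^j(X_\reg,2j-i)_\Q.
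\]
By \eqref{eqn sing small} and localization, the last group is $CH^j(X,2j-i)_\Q$.

(2) The case $j\leq m$ follows from (1). For the other case, let $\mathcal K$ be the cone of the fundamental class $\Q_X\to\omega_X\otimes\LL^{-d}$. It is supported on $X_\sing$. When $i>2j$, the group $H^i(X,\Q(j))$ is a quotient of $H^{i-1}(X,\mathcal K(j))$. It is therefore enough to prove that
\begin{equation}\label{eqn K vanish}
H^a(X,\mathcal K(b))=0\quad\text{whenever } a-b>d-c.
\end{equation}

For any morphism of varieties $g\colon Y\to X$, we have $H^a(X,g_!\Q(b))=0$ when $a-b>\dim Y$. Indeed, embed $Y$ as a dense open subset of a proper $X$-scheme, and apply the vanishing recalled in \S\ref{sub motives} to that scheme and to the boundary.

Let $\iota\colon S\to X$ be a stratum from Theorem \ref{thm global}, of dimension $\delta$. If $p\colon Y\to S$ is smooth of relative dimension $\epsilon$, then $M_S(Y)\simeq p_!\Q\otimes\LL^\epsilon$. The preceding paragraph gives
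\[
H^a\big(X,\iota_!\mathcal F(b)\big)=0\quad\text{for } a-b>\delta
\]
when $\mathcal F=M_S(Y)$, and hence for every $\mathcal F\in\cC(S)$.

Now $\mathcal K|_S$ is an extension of $\Q_S[1]$ by an object $\mathcal F\otimes\LL^{c+\delta-d}$ with $\mathcal F\in\cC(S)$. The contribution of the latter vanishes for $a-b>d-c$. So does that of $\Q_S[1]$, because $\delta\leq d-c$. Since $\mathcal K$ is an iterated extension of the objects $\iota_!(\mathcal K|_S)$, this proves \eqref{eqn K vanish}.

(3) Let $i\geq d-2m$, which is positive by \eqref{eqn sing small}. For each $j$, either $j\leq m$ or $i+j>d-m$. By (2), every summand $H^{2j+i}(X,\Q(j))$ of $KH_{-i}(X)_\Q$ vanishes.
\end{proof}

\subsection{Complexes of Chow groups}\label{sub complexes}

We first recall the definition from \cite{burke}. Let $E$ be a projective simple normal crossings divisor in a smooth variety $Y$ of dimension $d$, and let $E^{[a]}$ be the disjoint union of the intersections of $a+1$ components. Let $\kappa_j$ be the complex
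\[
\cdots\to CH_j(E^{[1]})_\Q\to CH_j(E^{[0]})_\Q\to CH^{d-j}(E^{[0]})_\Q\to CH^{d-j}(E^{[1]})_\Q\to\cdots,
\]
with $CH_j(E^{[0]})_\Q$ in degree zero. The middle map is pushforward to $Y$ followed by pullback. The other maps are alternating sums of pushforwards or pullbacks. The variety $X$ has \emph{$RCH_m$-trivial singularities} if every closed point admits a resolution whose reduced fiber is such a divisor $E$, with $\kappa_0\simeq\Q[0]$ and $\kappa_j$ acyclic for $0<j\leq m$.

For non-isolated singularities, $\kappa_j$ also sees the exceptional divisors over neighboring singular points. In that setting we regard Theorem \ref{thm global} as the appropriate statement.

We will use Bondarko's exact weight complex functor $w$, from $\DM(\C)$ to the bounded homotopy category of Chow motives \cite{bondarko}. Suppose that $N$ has a finite increasing filtration with graded pieces $N_a[a]$, where the $N_a$ are Chow motives. Then $w(N)$ is the chain complex $N_\bullet$ formed by the connecting maps. Set
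\[
RCH_j(N)=\Hom(\LL^j,w(N)),
\]
a complex of $\Q$-vector spaces.

\begin{lemma}\label{lem weight}
If $N$ is divisible by $\LL^{c}$, then $RCH_j(N)$ is acyclic for $j<c$.
\end{lemma}

\begin{proof}
The object $N$ lies in the thick subcategory generated by the motives $M(Y)\otimes\LL^c$ with $Y$ smooth and projective. For these, $RCH_j$ is $CH_{j-c}(Y)_\Q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-thm cycles}(4) and (5)]
(4) Let $x\in X$ be a closed point. The motive $M_x(X)$ is divisible by $\LL^c$: this is Theorem \ref{thm local} if $x$ is singular, and otherwise $M_x(X)\simeq\LL^d$. Choose a resolution $Y\to X$ which is an isomorphism over a punctured neighborhood of $x$ and whose reduced fiber $E$ over $x$ is a simple normal crossings divisor. The blow-up triangle identifies the two cocones
\[
N:=\mathrm{Cone}\big(M(E)\to M_E(Y)\big)[-1]\simeq\mathrm{Cone}\big(\Q\to M_x(X)\big)[-1].
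\]
By Lemma \ref{lem weight}, $RCH_j(N)\simeq RCH_j(\Q)$ for $j\leq m$. The latter is $\Q[0]$ for $j=0$ and zero for $j>0$.

It remains to identify $RCH_j(N)$ with $\kappa_j$. The Mayer--Vietoris filtrations of $M(E)$ and $M_E(Y)$ combine to give a filtration of $N$ with graded pieces
\[
M(E^{[a]})[a]\quad\text{and}\quad M(E^{[a]})\otimes\LL^{a+1}[-a-1],\qquad a\geq0.
\]
Here we have used purity for the smooth strata of $E$ in $Y$. The connecting maps are pushforwards on the first family and Gysin maps on the second, and the middle map factors through $M(Y)$. Since $\dim E^{[a]}=d-a-1$,
\[
\Hom\big(\LL^j,M(E^{[a]})\otimes\LL^{a+1}\big)=CH_{j-a-1}(E^{[a]})_\Q=CH^{d-j}(E^{[a]})_\Q.
\]
Thus $RCH_j(N)\simeq\kappa_j$.

(5) The complex in the statement is $RCH_j(M(X))$. By Theorem \ref{thm global} and Lemma \ref{lem weight}, it is quasi-isomorphic to $RCH_j(M(X_\reg))$. Computing the latter from a normal crossings compactification of $X_\reg$ places it in non-positive homological degrees.
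\end{proof}

We conclude with the two statements about isolated hypersurface singularities. In this case $r=1$ and $\codim_VX_\sing=n$, so \eqref{eqn hypothesis} reads
\[
n\geq3\big(3n/\lct(\fa_X)\big)^{m+1}.
\]

\begin{proof}[Proof of Theorem \ref{intro-thm hypersurface}]
By Proposition \ref{prop lct}, $n/\lct(\fa_X)\leq e(X)$. So \eqref{eqn hypothesis} holds, and the proof of Theorem \ref{intro-thm cycles}(4) applies. If $m\geq1$ and $\me(X)\geq6n^{m/(m+1)}$, then $3(3e(X))^{m+1}\leq 3n/2^{m+1}\leq n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-cor milnor}]
Let $\mu$ be the Milnor number at the singular point $x$. The partial derivatives of $f$ form a regular sequence at $x$, so the ideal $\fj$ has Samuel multiplicity $\mu$. The inequality of de Fernex--Ein--Musta\c{t}\u{a} \cite[Theorem 0.1]{dfem} gives
\[
\lct_x(\fa_X)\geq\lct_x(\fj)\geq n/\mu^{1/n}\geq n/e.
\]
Hence \eqref{eqn hypothesis} holds near $x$, and we conclude as before.
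\end{proof}

\end{document}
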